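\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\title[The Corrected Durfee Conjecture]{The Corrected Durfee Conjecture
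for Complete Intersections of Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the corrected Durfee conjecture of Kerner and N\'emethi, with a
correction term built from the genera of general sections, for every isolated
complete intersection singularity of codimension $r\ge2$ and dimension at
least $15r$.
\end{abstract}

\maketitle

\section{Introduction}

Durfee-type inequalities compare two measures of an isolated singularity. The
Milnor number $\mu$ counts its vanishing cycles, and the geometric genus $p_g$
counts the conditions that it imposes on holomorphic forms of top degree. For
weighted homogeneous and Newton nondegenerate germs the comparison is a
lattice-point problem. An arbitrary germ has no such description.

Let $(X,0)\subset(\mathbb C^N,0)$ be a complete intersection of dimension
$n\ge2$ with an isolated singular point at the origin, and put $r=N-n$. Write
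$X_d$ for a general linear section of $X$ of dimension $d$ through the origin.
With $S(\cdot,\cdot)$ the Stirling numbers of the second kind, set
\[
 C_{n,r}=\binom{n+r-1}{n}\frac{(n+r)!}{r!\,S(n+r,r)} .
\]
Durfee \cite{Du78} conjectured that $6p_g\le\mu$ when $n=2$. Kerner and
N\'emethi showed that this fails in higher codimension and proposed the
\textbf{corrected Durfee conjecture} \cite{KN1,KN2}: for $n\ge3$,
\begin{equation}\label{eq:kn}
 C_{n,r}\,p_g\le\mu .
\end{equation}
The constant cannot be increased, since it is the limit of $\mu/p_g$ for cones
cut out by $r$ forms of the same large degree.

For hypersurfaces $C_{n,1}=(n+1)!$, and sharper results are known. Fu, Yau, and
Zuo \cite[Theorem~A]{FYZ} proved the Yau Geometric Conjecture, which corrects
\eqref{eq:kn} by a function of the multiplicity, for weighted homogeneous germs.
Liu, Yau, and Zhang removed the homogeneity assumption for $n\ge3$ and added
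terms involving the genera of general sections \cite[Theorems~1 and~2]{LYZ}. For
$r\ge2$, Kerner and N\'emethi verified \eqref{eq:kn} for homogeneous germs
\cite{KN2} and for Newton nondegenerate germs with sufficiently dilated diagrams
\cite{KN3}. For complete intersection surfaces, Enokizono \cite{En} proved
Durfee's weak conjecture on the signature.

Our main result makes no assumption on the form of the equations.

\begin{thmletter}\label{thm:A}
Let $r\ge2$ and $n\ge15r$, and put $h=\lfloor n/4\rfloor-3r$. Then
\[
 C_{n,r}\sum_{i=0}^{h}\binom hi\,p_g(X_{n-i})<\mu .
\]
In particular, $C_{n,r}\,p_g<\mu$.
\end{thmletter}

The proof starts from a bound with the right constant and an error term, which
holds in every dimension and codimension.

\begin{thmletter}\label{thm:B}
For all $n\ge2$ and $r\ge1$ we have $C_{n,r}\,p_g\le\mu+\mu(X_{n-1})$.
\end{thmletter}

\begin{remark}
These results fall short of the full conjecture. For $r\ge2$ and $3\le n<15r$ we
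prove Theorem~\ref{thm:B}, but not \eqref{eq:kn}. We have not optimized the
constant $15$.
\end{remark}

We reduce $X$ modulo a large prime $p$ and filter the Frobenius power of its
adjoint ideal by the order of vanishing along $X$. The result is a submodule of a
truncated polynomial ring, stable under the Rees algebra of the Jacobian module.
A convexity inequality between the slices of a cube and a simplex bounds its
colength, and this gives Theorem~\ref{thm:B}.

To remove the error term we divide elements repeatedly by a general linear form
$x$. The difficulty is that an element need not be divisible by $x$ when its
leading term is. We control this failure with an Euler operator in the directions
normal to $X$, whose denominator is a Jacobian minor. In a suitable range of low
degrees, almost all the quotients remain in the Frobenius power. The convexity
inequality then carries the gain to the higher degrees.

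Comparing the adjoint ideal with differential operators in characteristic $p$ is
the method used for hypersurfaces in \cite{LYZ}, and a related Frobenius count
due to Du is described in \cite[\S1.2]{LYZ}. Convexity of covolumes \cite{KK} was
applied to \eqref{eq:kn} in \cite{KN3}.

Section~\ref{sec:prelim} sets up the reduction modulo $p$ and lists the results
that we quote. Section~\ref{sec:colength} contains the colength estimates and the
proof of Theorem~\ref{thm:B}. Theorem~\ref{thm:A} is proved in
Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The invariants and general sections}

By finite determinacy, $X$ is defined by polynomials $f_1,\dots,f_r$. Fix a
resolution $\pi\colon Y\to X$ that is an isomorphism away from the origin and
satisfies $\fm\cO_Y=\cO_Y(-Z)$ for a divisor $Z$, where $\fm$ is the maximal
ideal. Then choose very general linear coordinates $z_1,\dots,z_N$, and put
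\[
 x=z_N,\qquad \cO=\mathbb C[[z]],\qquad I=(f_1,\dots,f_r),\qquad
 R_d=\cO/(I,z_{d+r+1},\dots,z_N).
\]
Thus $R_d$ is the completed local ring of $X_d$. Its multiplicity $v$ does not
depend on $d$. Write $\mu_d=\mu(X_d)$, with $\mu_0=v-1$, and put
\begin{equation}\label{eq:V}
 e_d=\mu_d+\mu_{d-1},\qquad
 V_d=\frac{(r-1)!}{(d+r-1)!}\,e_d=\frac{v\,u_d^{\,d}}{d!}\qquad(1\le d\le n).
\end{equation}
The last equality defines $u_d>0$. We write $\ell$ for length and $e(\fa)$ for
Hilbert--Samuel multiplicity, with $e(\fa)=0$ for the unit ideal.

Let $y=(y_1,\dots,y_r)$ be variables of degree one. For a graded $R_d$-subalgebra
$\cA\subset R_d[y]$ such that $\cA_1$ has finite colength, define
\[
 \vol\cA=\limsup_{J\to\infty}
 \frac{\ell(R_d[y]_J/\cA_J)}{J^d\binom{J+r-1}{r-1}} .
\]
The main example is
\[
 \cR_d=R_d[\xi_1,\dots,\xi_{d+r-1}],\qquad
 \xi_i=\sum_{k=1}^r(\partial_if_k)\,y_k .
\]

Let $\phi_r$ be the density of a sum of $r$ independent variables that are
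uniform on $[0,1]$. Put $w_d(j)=j^d\phi_r(j)$ and $m_d=\int_0^rw_d$. The moment
generating function $((e^t-1)/t)^r$ gives
\begin{equation}\label{eq:moments}
 m_d=\frac{d!\,r!\,S(d+r,r)}{(d+r)!}\le\frac{d!\,r^{d+r}}{(d+r)!},
 \qquad C_{d,r}=\frac{(d+r-1)!}{(r-1)!\,m_d}.
\end{equation}
In particular $V_dm_d=e_d/C_{d,r}$.

\subsection{Adjoint ideals and reduction modulo \texorpdfstring{$p$}{p}}

Let $\omega$ be the residue form that generates $\omega_X$. For an integer
$t\ge0$, let $\tau_t\subset\cO$ be the ideal of those $g$ for which $g\omega$ is
a section of $\omega_Y(-tZ)$. The divisor of $x$ on $Y$ is $Z+Y'$, where $Y'$ is
smooth and has no exceptional component. Hence
\begin{equation}\label{eq:tau}
 I\subset\tau_t,\qquad \fm^t\tau_0\subset\tau_t,\qquad
 \tau_{t+1}:x=\tau_t,\qquad \ell(\cO/\tau_0)=p_g .
\end{equation}

\begin{lemma}\label{lem:genera}
For $0\le t\le n-2$ we have
$\ell(\cO/\tau_t)=\sum_{i=0}^t\binom tip_g(X_{n-i})$.
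\end{lemma}

\begin{proof}
Multiplication by $x$ and adjunction give an exact sequence
\[
 0\to\omega_Y(-tZ)\to\omega_Y(-(t+1)Z)\to\omega_{Y'}(-tZ)\to0 .
\]
It remains exact under $\pi_*$ by relative Kawamata--Viehweg vanishing. Compare
it with $0\to\omega_X\to\omega_X\to\omega_{X_{n-1}}\to0$. We find that
$\ell(\cO/\tau_{t+1})-\ell(\cO/\tau_t)$ is the colength of the ideal $\tau_t$ of
$X_{n-1}$. The formula follows by induction on $t$.
\end{proof}

All these data are defined over a countable algebraically closed field
$\mathbb K\subset\mathbb C$. Write $\mathbb K$ as an increasing union of finitely
generated rings, and choose a homomorphism from each of them to some
$\overline{\mathbb F}_p$. This gives a sequence of reductions with $p\to\infty$,
and all limits in $p$ are taken along it. Each fixed polynomial identity and the
colength of each fixed $\fm$-primary ideal are preserved for large $p$. The same
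holds for the stated properties of $\pi$ and $x$, and for each fixed direct image
$\pi_*\omega_Y(-tZ)$. We keep the same notation in characteristic $p$. There we
define all the $\tau_t$ by the reduced resolution, so that \eqref{eq:tau} holds.

Let $\Tr\colon\cO\to\cO$ be the Frobenius trace. It is additive, satisfies
$\Tr(g^pg')=g\Tr(g')$, and vanishes on partial derivatives. The map
\begin{equation}\label{eq:components}
 g\longmapsto\bigl(\Tr(z^\beta g)\bigr)_{\beta\in\{0,\dots,p-1\}^N}
\end{equation}
is a semilinear bijection $\cO\to\cO^{p^N}$. It takes the Frobenius power
$\fa^{[p]}$ of an ideal onto $\fa^{\oplus p^N}$. Put $f=f_1\cdots f_r$. The
Cartier operator of $X$ sends $g\omega$ to $\Tr(f^{p-1}g)\,\omega$; compare
\cite{Fe}. On the smooth variety $Y$ it maps $\omega_Y(-ptZ)$ to
$\omega_Y(-tZ)$. Therefore
\begin{equation}\label{eq:cartier}
 \Tr(f^{p-1}\tau_{pt})\subset\tau_t,\qquad\text{and so}\qquad
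 f^{p-1}\tau_{pt}\subset\tau_t^{[p]} .
\end{equation}

Put $\Lambda=\cO/I^{[p]}$. For $a\in\{0,\dots,p-1\}^r$, write
\[
 y^a=\prod_{k=1}^r(-1)^{a_k}a_k!\,f_k^{\,p-1-a_k}\in\Lambda,
 \qquad E_J=\sum_{|a|\le J}\cO\,y^a .
\]
Since the $f_k$ form a regular sequence, the associated graded module of the
increasing filtration $E$ is
\[
 T=R_n[y]/(y_1^p,\dots,y_r^p).
\]
The derivation $\partial_i$ acts on $\Lambda$ and induces multiplication by
$\xi_i$ on $T$. Multiplication by $f_k$ maps $E_J$ to $E_{J-1}$ and induces
$-\partial/\partial y_k$. For a submodule $P\subset\Lambda$, we write
$\gr P\subset T$ for its module of leading terms.

\subsection{External estimates}

We quote four results.

\begin{theorem}[L\^e, Greuel, Buchsbaum--Rim; see \cite{Lo,BR,Ga}]
\label{thm:lg}
For $1\le d\le n$, the element $\xi_{d+r}$ is integral over $\cR_d$, and
\[
 \ell\bigl(R_d[y]_J/(\cR_d)_J\bigr)
 =e_d\,\frac{J^{d+r-1}}{(d+r-1)!}+O(J^{d+r-2}).
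\]
The same formula holds after adjoining to $\cR_d$ linear forms integral over it.
\end{theorem}

By restriction and transitivity, every $\xi_i$ is integral over $\cR_d$. Thus
$\cR_d$ has volume $V_d$, also after adjoining some of the $\xi_i$.

\begin{theorem}[Teissier, Rees--Sharp \cite{RS}]\label{thm:rs}
For ideals of finite colength in $R_d$,
\[
 e(\fa\mathfrak b)^{1/d}\le e(\fa)^{1/d}+e(\mathfrak b)^{1/d}.
\]
\end{theorem}

\begin{theorem}[Lazarsfeld--Musta\c t\u a \cite{LM}, Cutkosky \cite{Cu}]
\label{thm:vm}
Let $d\ge2$, and let $\fa_m\subset R_d$ be ideals of finite colength with
$\fa_m\fa_{m'}\subset\fa_{m+m'}$. Then $d!\,\ell(R_d/\fa_m)/m^d$ and
$e(\fa_m)/m^d$ converge to the same limit.
\end{theorem}

\begin{theorem}[Brunn's theorem for the cube]\label{thm:brunn}
For $r\ge2$, the function $\phi_r^{1/(r-1)}$ is concave on $[0,r]$.
\end{theorem}

It follows that $\phi_r(j)/j^{r-1}$ is nonincreasing and that
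$\phi_r(j)/(r-j)^{r-1}$ is nondecreasing on $(0,r)$. The first property gives
\begin{equation}\label{eq:scaling}
 \int_0^{\theta k}w_d\ge\theta^{d+r}\int_0^kw_d
 \qquad(0<\theta\le1,\ 0<k\le r).
\end{equation}

\section{Colength estimates in a truncated polynomial ring}\label{sec:colength}

The constants in the first lemma do not depend on the characteristic.

\begin{lemma}\label{lem:minkowski}
Let $R$ be a complete Cohen--Macaulay local ring of dimension $d\ge1$ that
contains a field, and let $\fq$ be a parameter ideal. If $U\subset R^\rho$ has
finite colength, then for every integer $t\ge0$,
\[
 \ell(R^\rho/\fq^tU)^{1/d}
 \le\ell(R^\rho/U)^{1/d}+(t+d)\bigl(\rho\,e(\fq)/d!\bigr)^{1/d}.
\]
\end{lemma}

\begin{proof}
The module $R^\rho$ is free of rank $\rho\,e(\fq)$ over the power series ring on
the generators of $\fq$. Passing to initial modules, we may assume that $U$ is a
direct sum of $\rho\,e(\fq)$ monomial ideals $\mathfrak b$.

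Let $\Gamma(\mathfrak b)$ be the union of the orthants $a+\mathbb R_{\ge0}^d$
over the exponents $a$ of $\mathfrak b$. For $\theta$ in the standard simplex,
let $\gamma_{\mathfrak b}(\theta)$ be the least $s$ with
$s\theta\in\Gamma(\mathfrak b)$. The colength of $\mathfrak b$ is the volume of
the complement of $\Gamma(\mathfrak b)$, which is the mean of
$\gamma_{\mathfrak b}^d/d!$. Moreover,
$\gamma_{\fq^t\mathfrak b}\le\gamma_{\mathfrak b}+t+d$. Now apply the triangle
inequality in $L^d$ of $\rho\,e(\fq)$ copies of the simplex.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $2\le d\le n$ and $\sigma>0$. The algebra
$\cR_d^\sigma=\bigoplus_J\bigl((\cR_d)_J:z_{d+r}^{\lfloor\sigma J\rfloor}\bigr)$
satisfies
\[
 \vol\cR_d^\sigma\le V_d-\frac v{(d-1)!}\int_0^\sigma(u_{d-1}-t)_+^{d-1}\,dt .
\]
Consequently $u_1\le u_2\le\dots\le u_n$, and
\begin{equation}\label{eq:twist}
 \vol\cR_n^\sigma\le V_n-V_{n-1}
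 \Bigl(\sigma-\frac{(n-1)\sigma^2}{2u_{n-1}}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We work over $\mathbb C$. Put $z=z_{d+r}$ and
$B=R_d[y]_J/\cR_d[\xi_{d+r}]_J$. The module $B$ does not depend on the
coordinates of $\mathbb C^{d+r}$, so $z$ is a general linear form for it.

We use a standard argument from the theory of generic initial ideals \cite{Gr}.
Let $z^tg=0$ in $B$, and let $z'$ be a linear form. The rank of
$(z+\epsilon z')^t$ on $B$ is constant for small $\epsilon$. Thus $g$ is a limit
of elements $g_\epsilon$ killed by $(z+\epsilon z')^t$. Then
$\epsilon^tz'^tg_\epsilon\in zB$, and so $z'^tg\in zB$. The powers $z'^t$ span
the forms of degree $t$, whence $\fm^tg\subset zB$.

It follows that $z^tB/z^{t+1}B$ surjects onto $B'/(0:\fm^t)$, where $B'=B/zB$.
Put $\rho=\binom{J+r-1}{r-1}$. By Theorem~\ref{thm:lg},
$\ell(B')\sim\rho V_{d-1}J^{d-1}$. Apply Lemma~\ref{lem:minkowski} over
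$R_{d-1}$ to a minimal reduction of $\fm$. This gives
\[
 \ell(z^tB/z^{t+1}B)\ge
 \frac{\rho v}{(d-1)!}\bigl(u_{d-1}J-t-o(J)\bigr)_+^{d-1}.
\]
The colength of $(\cR_d^\sigma)_J$ is at most that of $(\cR_d)_J$ minus
$\ell(B/z^{\lfloor\sigma J\rfloor}B)$. Summing over $t$ proves the first
assertion. Taking $\sigma=u_{d-1}$ and using $\vol\cR_d^\sigma\ge0$ gives
$u_d\ge u_{d-1}$. Bernoulli's inequality gives \eqref{eq:twist}.
\end{proof}

Let $\upsilon_r$ be a uniformly distributed point of the simplex
$\{\beta\in\mathbb R_{\ge0}^r:|\beta|=1\}$, and put
$H_j=\{\alpha\in[0,1]^r:|\alpha|=j\}$. The existence of an increasing coupling of
the slices $H_j$ goes back to Efron \cite{Ef}. We also need a bound on its
increments.

\begin{lemma}\label{lem:coupling}
For $0<j<j'<r$ there are random points $\alpha$ and $\alpha'$, uniform on $H_j$
and $H_{j'}$, such that $\beta=(\alpha'-\alpha)/(j'-j)$ has positive coordinates
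almost surely and
\[
 \Ex\,g(\beta)\le\Ex\,g(\upsilon_r)
\]
for every bounded convex function $g$ on the open simplex.
\end{lemma}

\begin{proof}
We construct a random coordinatewise nondecreasing path $\alpha_r(j)$, $0<j<r$,
with two properties. The point $\alpha_r(j)$ is uniform on $H_j$, and its right
derivative satisfies $\Ex\,g(\dot\alpha_r(j))\le\Ex\,g(\upsilon_r)$ for every
continuous convex $g$ on the closed simplex. Jensen's inequality then gives the
same bound for $\beta$. Taking $g=(1-\beta_i/\epsilon)_+$ shows that $\beta_i>0$
almost surely, and the general $g$ follows by monotone approximation.

The case $r=1$ is trivial. For $r\ge2$, put $\phi=\phi_{r-1}$, and let $\Pi$ be
its distribution function. Let $\theta$ be uniform on $(0,1)$ and independent of
$\alpha_{r-1}$. Define $t(j)\in(0,r-1)$ and $\alpha_r(j)$ by
\[
 \Pi(t(j))=(1-\theta)\Pi(j-1)+\theta\,\Pi(j),\qquad
 \alpha_r(j)=\bigl(\alpha_{r-1}(t(j)),\,j-t(j)\bigr).
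\]
The density of $t(j)$ is proportional to $\phi$ on $[j-1,j]$, so $\alpha_r(j)$ is
uniform on $H_j$. With $\lambda=\dot t(j)$ we have
$\dot\alpha_r=(\lambda\dot\alpha_{r-1},1-\lambda)$.

The function $\lambda\mapsto\Ex\,g(\lambda\upsilon_{r-1},1-\lambda)$ is convex,
and its expectation at $\theta^{1/(r-1)}$ is $\Ex\,g(\upsilon_r)$. By induction,
it suffices to show that $0\le\lambda\le1$ and that $\lambda$ is dominated by
$\theta^{1/(r-1)}$ in the convex order. For $r=2$, the variable $\lambda$ is
$\theta$ or $1-\theta$, and there is nothing to prove.

Let $r\ge3$. The function $\psi=(\phi\circ\Pi^{-1})^{(r-1)/(r-2)}$ has derivative
$(r-1)(\phi^{1/(r-2)})'\circ\Pi^{-1}$. It is therefore concave by
Theorem~\ref{thm:brunn}. Hence $\phi\circ\Pi^{-1}$ is concave as well, and
\[
 \lambda=\frac{(1-\theta)\phi(j-1)+\theta\phi(j)}{\phi(t(j))}\in[0,1].
\]
As a function of $\theta$, we have $\lambda^{r-1}=c^{r-1}/\tilde\psi^{r-2}$, with
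$c\ge0$ affine and $\tilde\psi>0$ concave. Thus $\lambda^{r-1}$ is convex in
$\theta$.

The probability that $\lambda^{r-1}\le s$ is therefore zero up to some value of
$s$ and concave from there on. It equals $1$ at $s=1$. So its difference with $s$
is first nonpositive and then nonnegative. By symmetry $\Ex\,t(j)=(r-1)j/r$,
whence $\Ex\lambda=(r-1)/r=\Ex\,\theta^{1/(r-1)}$. Equal means and a single
crossing of the distribution functions in this direction give the required convex
order \cite{KaN}.
\end{proof}

Fix $R=R_d$ with $d\ge2$, and a graded subalgebra $\cA\subset R[y]$ with $\cA_1$
of finite colength. Order the monomials in $y$ lexicographically. Let
$\fa_a\subset R$ be the ideal of coefficients of $y^a$ in those elements of
$\cA_{|a|}$ that involve no larger monomial. Then
\[
 \fa_a\fa_b\subset\fa_{a+b},\qquad
 \ell(R[y]_J/\cA_J)=\sum_{|a|=J}\ell(R/\fa_a).
\]
Fix a parameter ideal $\fq_0$ with $\fq_0R[y]_1\subset\cA_1$, and write
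$\varepsilon(\fa)=(e(\fa)/d!)^{1/d}$.

\begin{lemma}\label{lem:convex}
There is a convex function $s$ on $\mathbb R_{>0}^r$, homogeneous of degree one,
such that $\varepsilon(\fa_a)/t\to s(\beta)$ whenever $t\to\infty$ and
$a/t\to\beta$. It satisfies
\[
 \Ex\,s(\upsilon_r)^d\le\vol\cA .
\]
If $\cA$ is generated by linear forms, and $\fd$ is the ideal of $r\times r$
minors of their matrix, then $\varepsilon(\fd)\le r(\vol\cA)^{1/d}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:rs}, the function $a\mapsto\varepsilon(\fa_a)$ is subadditive
and at most $\varepsilon(\fq_0)|a|$. Suppose that the direction of $b$ is close
to that of $\beta$. Every large $a$ with direction close to $\beta$ is a multiple
of $b$ plus a relatively small nonnegative vector. Hence the upper and lower
limits of $\varepsilon(\fa_a)/t$ agree. The limit $s$ is subadditive and
homogeneous, so it is convex and continuous.

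Take a rational $\beta'$ with $\beta'_i>\beta_i$ for all $i$, and integer points
$a'$ on its ray with $a'/t\to\beta'$. Then
$\fq_0^{|a'-a|}\fa_a\subset\fa_{a'}$. Lemma~\ref{lem:minkowski} and
Theorem~\ref{thm:vm} give
\[
 \liminf\ell(R/\fa_a)^{1/d}/t\ge s(\beta')-\varepsilon(\fq_0)|\beta'-\beta|.
\]
Letting $\beta'\to\beta$ and applying Fatou's lemma yields
$\Ex\,s(\upsilon_r)^d\le\vol\cA$.

For the last assertion, put $\rho=\binom{J+r-1}{r-1}$. The ideal
$\prod_{|a|=J}\fa_a$ is generated by determinants of triangular matrices with
columns in $\cA_J$. Over any discrete valuation ring of the fraction field that
contains $R$, the lattice generated by $\cA_J$ has determinant $\fd^{J\rho/r}$.
So the product is integral over $\fd^{J\rho/r}$, and Theorem~\ref{thm:rs} gives
\[
 \frac{J\rho}r\,\varepsilon(\fd)\le\sum_{|a|=J}\varepsilon(\fa_a).
\]
Letting $J\to\infty$, we obtain
$\varepsilon(\fd)\le r\,\Ex\,s(\upsilon_r)\le r(\vol\cA)^{1/d}$.
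\end{proof}

Suppose now that $\cA$ is defined over $\mathbb K$. For each reduction, let $U$
be a graded $R$-submodule of $T^{(d)}=R[y]/(y_1^p,\dots,y_r^p)$. We call $U$
\emph{$\cA$-stable} if each fixed element of $\cA$ with polynomial coefficients
over $\mathbb K$ multiplies $U$ into itself for all large $p$. For $0<k\le r$,
define the deficit
\[
 D_U(k)=\vol\cA\int_0^kw_d-p^{-d-r}\sum_{J\le pk}\ell(T^{(d)}_J/U_J).
\]

\begin{proposition}\label{prop:monotone}
Let $U$ be $\cA$-stable, with $\ell(R/U_0)=O(p^d)$. Then
$\ell(T^{(d)}_J/U_J)=O(p^{d+r-1})$ uniformly in $J$, and the following hold.
\begin{enumerate}
\item If $\ell(R/U_0)$ is bounded, then for $0<j<r$ and $J=\lfloor pj\rfloor$,
\[
 \limsup p^{1-d-r}\,\ell(T^{(d)}_J/U_J)\le w_d(j)\vol\cA .
\]
\item For $0<k<r$,
\[
 \frac{D_U(r)}{m_{d-1}}\ge\frac{D_U(k)}{\int_0^kw_{d-1}}-o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $a\in\{0,\dots,p-1\}^r$, define the leading ideal $\fu_a$ of $U$ in the same
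way as $\fa_a$, and put $\ell_a=\ell(R/\fu_a)$. Since
$\fq_0^{|a|}U_0\subset\fu_a$, Lemma~\ref{lem:minkowski} gives
\begin{equation}\label{eq:crude}
 \ell_a^{1/d}\le\ell(R/U_0)^{1/d}+\varepsilon(\fq_0)(|a|+d).
\end{equation}
This proves the uniform bound.

Suppose that $(a'-a)/p\to\beta\in\mathbb R_{>0}^r$. Fix a large $b$ with
direction close to $\beta$, and a minimal reduction $\fq$ of $\fa_b$ (the unit
ideal if $\fa_b=R$). Write $a'-a=mb+b'$ with $b'\ge0$ and $m$ maximal. Stability
gives $\fq_0^{|b'|}\fq^m\fu_a\subset\fu_{a'}$ for large $p$. Apply
Lemma~\ref{lem:minkowski} twice, let $p\to\infty$, and then let $b\to\infty$ in
the direction of $\beta$. We obtain
\[
 \ell_{a'}^{1/d}\le\ell_a^{1/d}+p\,s(\beta)+o(p).
\]
If moreover $|a|/p\to j>0$ and $|a'|/p\to j'$, then convexity of $t\mapsto t^d$
turns this into
\begin{equation}\label{eq:step}
 \frac{\ell_{a'}}{p^dj'^{\,d-1}}\le\frac{\ell_a}{p^dj^{\,d-1}}
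 +(j'-j)\,s\Bigl(\frac\beta{j'-j}\Bigr)^d+o(1).
\end{equation}

Let $\psi_p(j)$ be the mean of $\ell_a/p^d$ over $|a|=\lfloor pj\rfloor$. There
are $p^{r-1}(\phi_r(j)+o(1))$ such indices. Take $\alpha$ and $\alpha'$ from
Lemma~\ref{lem:coupling}. Round the first $r-1$ coordinates of $p\alpha$ down,
and choose the last so that the sum is $\lfloor pj\rfloor$. The resulting index
$a$ is uniformly distributed up to $o(1)$ in total variation. Define $a'$ from
$\alpha'$ in the same way. Taking expectations in \eqref{eq:step} and using
Lemmas~\ref{lem:coupling} and~\ref{lem:convex}, we get
\begin{equation}\label{eq:growth}
 \frac{\psi_p(j')}{j'^{\,d-1}}\le\frac{\psi_p(j)}{j^{\,d-1}}
 +(j'-j)\vol\cA+o(1).
\end{equation}

In case (1), \eqref{eq:crude} gives $\limsup\psi_p(j)=O(j^d)$. Letting $j\to0$ in
\eqref{eq:growth} proves (1).

For (2), put $g_p(j)=j\vol\cA-\psi_p(j)/j^{d-1}$. The functions $g_pw_{d-1}$ are
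uniformly bounded, and $D_U(k)=\int_0^kg_pw_{d-1}+o(1)$. By \eqref{eq:growth},
$\liminf\bigl(g_p(j')-g_p(j)\bigr)\ge0$ whenever $j<j'$. Multiply by
$w_{d-1}(j)w_{d-1}(j')$ and integrate over $j<k<j'$. Fatou's lemma gives (2).
\end{proof}

By the uniform bound and Fatou's lemma, the estimate in (1) can be summed over
any interval of degrees. We do so without further comment.

\begin{theorem}[Theorem~\ref{thm:B}, restated]
We have $C_{n,r}\,p_g\le e_n$.
\end{theorem}

\begin{proof}
The submodule $\tau_0^{[p]}/I^{[p]}$ of $\Lambda$ is preserved by all the
$\partial_i$. Its module $U$ of leading terms is therefore $\cR_n$-stable. It has
colength $p^Np_g$, and $\tau_0R_n\subset U_0$ by \eqref{eq:cartier}.
Proposition~\ref{prop:monotone}(1) gives $p_g\le V_nm_n=e_n/C_{n,r}$.
\end{proof}

\section{Proof of the corrected Durfee inequality}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $r\ge2$, $n\ge15r$, and $h=\lfloor n/4\rfloor-3r$. If
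$L=\ell(\cO/\tau_h)$ is positive, then
\[
 C_{n,r}\,L\le e_n-e_{n-1}=\mu-\mu_{n-2}.
\]
\end{theorem}

\begin{proof}
Note that $n\ge30$, $N\ge16r\ge32$, and $h\ge0$. Fix
\[
 \sigma=\frac{15}{4(n-1)},\qquad k=\frac{4r}5,\qquad
 k_1=\Bigl(1-\frac3n\Bigr)k,\qquad k_2=\frac k{1+\sigma/n},\qquad
 \eta=\frac{(5N/16)^N}{N!}.
\]
By Stirling's inequality, $\eta\le0.85^N/\sqrt{2\pi N}$. Thus
\begin{equation}\label{eq:constants}
 N\eta\le0.013,\qquad 4k+h\le N/4 .
\end{equation}
Put $K=\lfloor pk\rfloor$, $K_1=\lfloor pk_1\rfloor$, and
\[
 W=\tau_h^{[p]}/I^{[p]},\qquad \Delta=\ell\bigl(\cO/(\tau_h,x)\bigr)\ge1 .
\]
Then $\ell(\Lambda/W)=p^NL$ and $\ell(\Lambda/(W+x\Lambda))=p^{N-1}\Delta$.

Call a vector field \emph{relative} if it kills $x$. Define submodules
$F_J\subset E_J$ by
\[
 F_0=E_0,\qquad F_{J+1}=F_J+\sum_{i<N}\partial_iF_J,
\]
and put $F_J=0$ for $J<0$. The image $M_J$ of $F_J$ in $T_J$ is the image of
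$(\cR_n)_J$. Put $G_J=T_J/M_J$. Define $F_J^\circ$ by the same recursion,
starting from $\tau_0E_0$. Since $x^{p_g}\in\tau_0$, we have
$x^{p_g}F_J\subset F_J^\circ$. Integration by parts and \eqref{eq:cartier} give
\begin{equation}\label{eq:parts}
 \Tr(\fm^{J+pt}F_J^\circ)\subset\tau_t\qquad(t\ge0).
\end{equation}
Here the trace of an element of $\Lambda$ is well defined modulo $I$.

\medskip
\noindent\textbf{(1) The hyperplane section.}
We claim that
\begin{equation}\label{eq:Delta}
 \Delta\le2V_{n-1}m_{n-1}.
\end{equation}
Let $U'\subset T^{(n-1)}$ be the module of leading terms of the image of $W$ in
$\Lambda/x\Lambda$. It is $\cR_{n-1}$-stable. By \eqref{eq:cartier}, $U'_0$
contains $\fm^{ph+p_g}$, so its colength is $O(p^{n-1})$.

The class of $g$ in $\Lambda/(W+x\Lambda)$ is determined by the classes of
$\Tr(z^\beta g)$ in $\cO/(\tau_h,x)$ with $\beta_N=p-1$. For $g\in F_K^\circ$,
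these vanish when $|\beta|\ge K+ph$, by \eqref{eq:parts}. So the image of
$F_K^\circ$ in $\Lambda/(W+x\Lambda)$ has length at most
\[
 \Delta\,p^{N-1}\Bigl(\frac{(N/4)^{N-1}}{(N-1)!}+o(1)\Bigr).
\]
On the other hand, apply Proposition~\ref{prop:monotone}(1) to the image of
$\bigoplus_J\tau_0M_J$ in $T^{(n-1)}$. This gives
\[
 \ell\bigl(E_K/(F_K^\circ+xE_K)\bigr)
 \le p^{N-1}\Bigl(V_{n-1}\int_0^kw_{n-1}+o(1)\Bigr).
\]
Together these bounds show that
$D_{U'}(k)\ge-\Delta(N/4)^{N-1}/(N-1)!-o(1)$.
Proposition~\ref{prop:monotone}(2) and \eqref{eq:scaling} now give
\[
 V_{n-1}m_{n-1}-\Delta\ge
 -\Delta\Bigl(\frac54\Bigr)^{N-2}\frac{(N/4)^{N-1}}{(N-1)!}\ge-4\eta\Delta .
\]
Since $4\eta\le1/2$, this proves \eqref{eq:Delta}.

\medskip
\noindent\textbf{(2) The bound $u_{n-1}>5$.}
Suppose that $u_{n-1}\le5$. By Lemma~\ref{lem:twist}, $e_1=rvu_1\le5rv$. Let the
reduced curve $X_1\subset\mathbb C^{r+1}$ have $b$ branches and delta invariant
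$\delta_1$. The formula $\mu_1=2\delta_1-b+1$ of \cite{BG} and the inequality
$b\le v$ give $2\delta_1\le e_1$.

The ideal $\fm^{3r}$ has colength $3rv$ in the normalization of $R_1$, and
colength at most $\binom{4r}{r+1}$ in $R_1$. Hence
\[
 3rv\le\delta_1+\binom{4r}{r+1}\le\frac52rv+2^{4r-1},
\]
so that $v\le16^r/r$. By \eqref{eq:Delta}, \eqref{eq:V}, and \eqref{eq:moments},
\[
 1\le\Delta\le2v\,\frac{5^{n-1}r^{N-1}}{(N-1)!}
 \le\frac{2N}{5r^2}\Bigl(\frac{16}5\Bigr)^r\frac{(5r)^N}{N!}
 \le\frac N{10}\,(1.08\cdot0.85)^N<1 .
\]
This is a contradiction.

\medskip
\noindent\textbf{(3) A normal Euler operator.}
Let $\fd$ be the ideal generated by the $r\times r$ minors of
$(\partial_if_m)_{i<N}$, and let $\delta$ be one of these minors. By Cramer's
rule there are relative vector fields $\nu_1,\dots,\nu_r$ with
$\nu_m(f_m)=\delta$ and $\nu_m(f_{m'})=0$ for $m'\ne m$. Define an operator on
$\Lambda$ by
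\[
 \vartheta_\delta(g)=\sum_{m=1}^r\nu_m(f_mg).
\]
It commutes with $x$, preserves each $E_J$, and acts on $T_J$ as multiplication
by $-J\delta$. We claim that
\begin{equation}\label{eq:ladder}
 (\vartheta_\delta+J\delta)E_J\subset E_{J-1},\qquad
 (\vartheta_\delta+J\delta)F_J\subset F_{J-1}.
\end{equation}

The first inclusion is immediate. For the second, we make two observations, both
proved by induction on $J$. First, $f_mF_J\subset F_{J-1}$, because
$[f_m,\partial_i]$ is a function. Hence $\vartheta_\delta$ preserves $F_J$.
Second, a relative vector field $\zeta$ that kills all the $f_m$ preserves $F_J$.
Indeed, it preserves $F_0$, and $[\zeta,\partial_i]$ is a relative vector field.

Now let $g\in F_{J-1}$ and $i<N$. The relative field
$\zeta=\delta\,\partial_i-\sum_m(\partial_if_m)\nu_m$ kills all the $f_m$.
Commuting $\partial_i$ past $\vartheta_\delta$ and $\delta$ gives
\[
 (\vartheta_\delta+J\delta)\,\partial_ig\equiv
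 \partial_i\bigl(\vartheta_\delta+(J-1)\delta\bigr)g+\zeta g
 \pmod{F_{J-1}} .
\]
By induction, both terms on the right lie in $F_{J-1}$. Since
$\vartheta_\delta F_0=0$, this proves \eqref{eq:ladder}.

\medskip
\noindent\textbf{(4) Repeated division by $x$.}
Define submodules of $\Lambda$ by
\[
 P_{K_1}=F_{K_1},\qquad P_{i+1}=(P_i:x^n)+F_{i+1}\qquad(K_1\le i<K).
\]
Since $\Lambda/E_i$ has no $x$-torsion, $(P_i:x^n)\subset E_i$. The kernel and
the cokernel of $x^n$ on $E_i/P_i$ have the same length. Therefore
\begin{equation}\label{eq:telescope}
 \ell(E_K/P_K)\le\sum_{J\le K}\ell(G_J)
 -\sum_{K_1\le i<K}\ell\bigl(E_i/(P_i+x^nE_i)\bigr).
\end{equation}

Put $U_{J,l}=(M_J:x^{nl})+x^nT_J$, so that
$T_J/U_{J,l}\cong x^{nl}G_J/x^{n(l+1)}G_J$. We claim that
\begin{equation}\label{eq:leading}
 \fd^{\,l}\cdot\gr_J(P_i+x^nE_i)\subset U_{J,l}
 \qquad\text{whenever } i=J+l,\ \ 0\le l<p .
\end{equation}
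In $\Lambda[1/x]$, put $\Phi_i=\sum_{t\ge0}x^{-nt}F_{i-t}$. Then
$P_i\subset\Phi_i$, and \eqref{eq:ladder} gives
$(\vartheta_\delta+i\delta)\Phi_i\subset x^{-n}\Phi_{i-1}$. Given minors
$\delta_1,\dots,\delta_l$, consider
\[
 \Theta=\bigl(\vartheta_{\delta_1}+(J+1)\delta_1\bigr)\circ\dots\circ
 \bigl(\vartheta_{\delta_l}+(J+l)\delta_l\bigr).
\]
This operator maps $P_i$ into $E_J\cap x^{-nl}\Phi_J$, whose image in $T_J$ lies
in $(M_J:x^{nl})$. It maps $x^nE_i$ into $x^nE_J$. Finally, it acts on $T_J$ as
multiplication by $l!\,\delta_1\cdots\delta_l$. As $l!$ is invertible,
\eqref{eq:leading} follows.

\medskip
\noindent\textbf{(5) An upper bound for $\ell(E_K/P_K)$.}
Choose $n-1$ elements of $\fd$ that generate a reduction of $\fd R_{n-1}$, and
let $\fq$ be the ideal they generate. It is a parameter ideal of multiplicity
$n\,e(\fd R_{n-1})$ in the Cohen--Macaulay ring $R_n/(x^n)$. By
Lemma~\ref{lem:convex} and Theorem~\ref{thm:lg},
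\[
 \varepsilon(\fd R_{n-1})\le r\,V_{n-1}^{1/(n-1)} .
\]

Let $k_1<j<k_2$ and $J=\lfloor pj\rfloor$, and let $\rho$ be the rank of $T_J$.
Proposition~\ref{prop:monotone}(1) on $X_{n-1}$ gives
\[
 \ell(T_J/U_{J,l})\le n\,\ell(G_J/xG_J)\le(1+o(1))\,n\rho V_{n-1}J^{n-1}.
\]
Apply Lemma~\ref{lem:minkowski} over $R_n/(x^n)$ to $(U_{J,l}:\fq^l)$. With
Bernoulli's inequality, the last two bounds yield
\begin{equation}\label{eq:loss}
 \ell\bigl(T_J/(U_{J,l}:\fd^{\,l})\bigr)\ge\ell(T_J/U_{J,l})
 -(1+o(1))(n-1)(l+n)\,r\,n\rho V_{n-1}J^{n-2}.
\end{equation}

Expand the last sum of \eqref{eq:telescope} by degrees, and consider the terms of
degree $J$ with $i=J+l$ and $0\le l<\sigma J/n$. For large $p$ these indices
satisfy $K_1\le i<K$ and $l<p$. By \eqref{eq:leading} and \eqref{eq:loss}, the
total contribution of degree $J$ to the right side of \eqref{eq:telescope} is at
most
\[
 \ell\bigl(x^{\lfloor\sigma J\rfloor}G_J\bigr)
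 +(1+o(1))\,\frac{(n-1)r\sigma^2}{2n}\,\rho V_{n-1}J^n .
\]
The first term is the colength of $(M_J:x^{\lfloor\sigma J\rfloor})$. These
modules form an $\cR_n^\sigma$-stable submodule of $T$, so
Proposition~\ref{prop:monotone}(1) and \eqref{eq:twist} apply to it. Moreover,
Step~(2) gives
\[
 \sigma-\frac{(n-1)\sigma^2}2\Bigl(\frac1{u_{n-1}}+\frac rn\Bigr)
 \ge\sigma-\frac{15\sigma}8\Bigl(\frac15+\frac1{15}\Bigr)=\frac\sigma2 .
\]
Every other degree $J\le K$ contributes at most $\ell(G_J)$, which is bounded by
Proposition~\ref{prop:monotone}(1) for $\cR_n$. Summing over $J$, we conclude
that
\begin{equation}\label{eq:gain}
 \limsup p^{-N}\ell(E_K/P_K)\le
 V_n\int_0^kw_n-\frac\sigma2V_{n-1}\int_{k_1}^{k_2}w_n .
\end{equation}

\medskip
\noindent\textbf{(6) Almost all of $P_K$ lies in $W$.}
Put $t=n(K-K_1)+p_g$, so that $x^tP_K\subset F_K^\circ$. Put also
\[
 \kappa=K+t+ph=p\,(4k+h+o(1)).
\]
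Let $g\in P_K$. For $\beta\in\{0,\dots,p-1\}^N$, let $i=i(\beta)\ge0$ be minimal
with $|\beta|+pi\ge\kappa$. For a large integer $s$, \eqref{eq:parts} gives
\[
 x^{s+i}\Tr(z^\beta g)=\Tr\bigl(z^\beta x^{p(s+i)-t}\cdot x^tg\bigr)
 \in\tau_{s+h}.
\]
By \eqref{eq:tau}, $\Tr(z^\beta g)$ lies in $(\tau_h:x^i)$, which has length at
most $i\Delta$ over $\tau_h$.

The sum $\sum_\beta i(\beta)$ counts the pairs $(\beta,i')$ with $i'\ge0$ and
$|\beta|+pi'<\kappa$. The corresponding monomials $z^\beta x^{pi'}$ are distinct
and have degree less than $\kappa$. Thus \eqref{eq:components},
\eqref{eq:constants}, and \eqref{eq:Delta} give
\begin{equation}\label{eq:cost}
 \limsup p^{-N}\ell\bigl((P_K+W)/W\bigr)
 \le2V_{n-1}m_{n-1}\frac{(N/4)^N}{N!}.
\end{equation}

\medskip
\noindent\textbf{(7) Completion of the proof.}
The module $U=\gr W$ is $\cR_n$-stable, and $U_0$ contains $\fm^{ph+p_g}$. We
have $D_U(r)=V_nm_n-L$ and
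\[
 \sum_{J\le K}\ell(T_J/U_J)=\ell\bigl(E_K/(W\cap E_K)\bigr)
 \le\ell(E_K/P_K)+\ell\bigl((P_K+W)/W\bigr).
\]
Put $A=\int_0^kw_{n-1}$. By \eqref{eq:scaling}, $m_{n-1}\le(5/4)^{N-1}A$.
Proposition~\ref{prop:monotone}(2), together with \eqref{eq:gain} and
\eqref{eq:cost}, therefore gives
\begin{equation}\label{eq:final}
 \frac{V_nm_n-L}{V_{n-1}m_{n-1}}\ge
 \frac{\sigma k_1}{2A}\int_{k_1}^{k_2}w_{n-1}-\frac85\eta .
\end{equation}

It remains to estimate the integral. The function $j^4(r-j)$ increases on
$[0,k]$. By Theorem~\ref{thm:brunn}, $w_{n-1}(j)/j^{n+3-4r}$ is then
nondecreasing on $(0,k]$. Hence
\[
 \int_0^{k_1}w_{n-1}\le\Bigl(1-\frac3n\Bigr)^{n-4r}A\le e^{-11/5}A\le0.111A .
\]
At the other end, \eqref{eq:scaling} gives
\[
 \int_{k_2}^kw_{n-1}\le\frac{(N-1)\sigma}nA
 =\frac{15}{4n}\cdot\frac{N-1}{n-1}A\le\frac18\cdot\frac{31}{29}A\le0.134A .
\]
Since $k_1\ge0.72r$ and $r\ge2$, the right side of \eqref{eq:final} is at least
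\[
 \frac{15}8\cdot0.72\cdot0.755\cdot\frac r{n-1}-\frac{0.021}N
 \ge\frac{1.019\,r-0.021}{N-1}\ge\frac r{N-1}.
\]
Finally, $m_n\le r\,m_{n-1}$. Using \eqref{eq:V} and \eqref{eq:moments}, we
obtain
\[
 L\le V_nm_n-\frac{V_{n-1}m_n}{N-1}=\frac{e_n-e_{n-1}}{C_{n,r}} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:genera}, the sum in Theorem~\ref{thm:A} equals $L$. Since $X$
and $X_{n-2}$ are singular, $\mu$ and $\mu_{n-2}$ are positive. The assertion is
thus trivial if $L=0$, and it follows from Theorem~\ref{thm:main} if $L>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} D.~A. Buchsbaum and D.~S. Rim, \emph{A generalized Koszul complex.
II. Depth and multiplicity}, Trans. Amer. Math. Soc. \textbf{111} (1964).

\bibitem{BG} R.-O. Buchweitz and G.-M. Greuel, \emph{The Milnor number and
deformations of complex curve singularities}, Invent. Math. \textbf{58} (1980).

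\bibitem{Cu} S.~D. Cutkosky, \emph{Multiplicities associated to graded families
of ideals}, Algebra Number Theory \textbf{7} (2013).

\bibitem{Du78} A.~H. Durfee, \emph{The signature of smoothings of complex surface
singularities}, Math. Ann. \textbf{232} (1978).

\bibitem{Ef} B. Efron, \emph{Increasing properties of P\'olya frequency
functions}, Ann. Math. Statist. \textbf{36} (1965).

\bibitem{En} M. Enokizono, \emph{Durfee-type inequality for complete intersection
surface singularities}, arXiv:1805.04999.

\bibitem{Fe} R. Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer.
Math. Soc. \textbf{278} (1983).

\bibitem{FYZ} S. Fu, S.~S.-T. Yau, and H. Zuo, \emph{The Yau Geometric Conjecture
for isolated hypersurface singularities}, arXiv preprint, October 2026.

\bibitem{Ga} T. Gaffney, \emph{Multiplicities and equisingularity of ICIS germs},
Invent. Math. \textbf{123} (1996).

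\bibitem{Gr} M. Green, \emph{Generic initial ideals}, in Six Lectures on
Commutative Algebra, Birkh\"auser, 1998.

\bibitem{KaN} S. Karlin and A. Novikoff, \emph{Generalized convex inequalities},
Pacific J. Math. \textbf{13} (1963).

\bibitem{KK} K. Kaveh and A. Khovanskii, \emph{Convex bodies and multiplicities
of ideals}, Proc. Steklov Inst. Math. \textbf{286} (2014).

\bibitem{KN1} D. Kerner and A. N\'emethi, \emph{A counterexample to Durfee's
conjecture}, arXiv:1109.4869.

\bibitem{KN2} D. Kerner and A. N\'emethi, \emph{The `corrected Durfee's
inequality' for homogeneous complete intersections}, arXiv:1111.1411.

\bibitem{KN3} D. Kerner and A. N\'emethi, \emph{Durfee-type bound for some
non-degenerate complete intersection singularities}, arXiv:1405.7494.

\bibitem{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated
to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

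\bibitem{LYZ} Z. Liu, S.~S.-T. Yau, and M. Zhang, \emph{The generalized Yau
geometric conjecture in higher dimensions}, arXiv:2612.21717.

\bibitem{Lo} E. Looijenga, \emph{Isolated Singular Points on Complete
Intersections}, Cambridge University Press, 1984.

\bibitem{RS} D. Rees and R.~Y. Sharp, \emph{On a theorem of B. Teissier on
multiplicities of ideals in local rings}, J. London Math. Soc. \textbf{18}
(1978).

\end{thebibliography}

\end{document}
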